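\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\DeclareMathOperator{\Res}{Res}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[K3 surfaces of degree eight]{Rational points on K3 surfaces of degree
eight with a pair of genus one fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points on the smooth K3 surfaces of degree eight which are
biquadratic covers of a split quadric. Away from the lines there are $O(B)$
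points of height at most $B$, and we obtain the asymptotic formula predicted by
Batyrev and Manin as soon as one of the two natural fibrations has a suitably
non-split fibre. We also give an asymptotic formula for the number of Euler
bricks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Batyrev and Manin \cite{BM} conjectured that for every $\ep>0$ a K3 surface has
a dense open subset containing only $O(B^\ep)$ rational points of height at most
$B$. For a surface in projective space it would follow that the number of points
lying on no line is $cB+o(B)$, the main term being supplied by the conics. Even
this consequence is hard to establish when the degree is small.

Billard \cite{Bil} and McKinnon \cite{McK} showed that rational curves dominate
the count on certain surfaces in $(\PP^1)^3$ and on Kummer surfaces of products,
for suitably chosen polarisations. For a general surface of degree $d$,
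Salberger's determinant method \cite{Sal} leads to the exponent $3/\sqrt d$.
This exceeds $1$ for $d=4,6$ and $8$, which are precisely the degrees of the K3
complete intersections.

We shall consider the surfaces of degree $8$ given by
\begin{equation}\label{X}
X:\quad x_0x_3=x_1x_2,\quad x_4^2=F(x_0,\dots,x_3),\quad
x_5^2=G(x_0,\dots,x_3)\quad\subset\PP^5_\Q,
\end{equation}
where $F$ and $G$ are integral quadratic forms. They depend on ten moduli. Let
$U$ be the complement of the lines in $X$, and put
\[
N(U,B)=\#\{x\in U(\Q): H(x)\le B\},
\]
where $H(x)=\max|x_i|$ for coprime integer coordinates. Omitting either $x_4$ or
$x_5$ maps $X$ to a quartic del Pezzo surface with a conic bundle. Browning and
Sofos \cite{BS} proved that the counting function of such a surface has order
$B(\log B)^{\rho-1}$ if there is a rational point, where $\rho\ge2$ is the
Picard rank. This is the closest earlier result that we know of. Our first
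theorem shows that no logarithm survives on $X$.

\begin{theorem}\label{T1}
If $X$ is smooth then $N(U,B)\ll B$.
\end{theorem}

This is best possible whenever $X$ contains a smooth conic with a rational
point.

The two rulings of the quadric $x_0x_3=x_1x_2$ give morphisms
$\pi_1,\pi_2:X\to\PP^1$, whose smooth fibres are quartic curves of genus one.
For a closed point $\theta\in\PP^1$, the absolute Galois group of $\Q(\theta)$
permutes the geometric components of $\pi_i^{-1}(\theta)$. Let
$\delta_i(\theta)$ be the proportion of its elements which fix some component of
multiplicity one, and define
\[
\kappa_i=\sum_\theta\bigl(1-\delta_i(\theta)\bigr),\qquad
\kappa=\tfrac12(\kappa_1+\kappa_2).
\]
A single fibre with $\delta_i(\theta)<1$ is enough for an asymptotic formula.

\begin{theorem}\label{T2}
Suppose that $X$ is smooth and that $\kappa>0$. Then
\[
N(U,B)=c_XB+O_\ep\bigl(B(\log B)^{-\kappa+\ep}\bigr)
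\]
for every $\ep>0$. Here $c_X=\sum_C c_C$, where $C$ runs over the finitely many
smooth conics over $\Q$ contained in fibres of $\pi_1$ or $\pi_2$, and
$c_C=\lim_{B\to\infty}B^{-1}N(C,B)$.
\end{theorem}

The hypothesis is a mild one. By Lemma \ref{kappa} we have $\kappa\ge\frac12$ if
either of the two del Pezzo quotients has Picard rank $2$, as it does in the
Galois general case. We are not aware of any earlier smooth K3 complete
intersection for which a formula $N(U,B)\sim cB$ with $c>0$ has been proved. As
an illustration, we show in \S\ref{sec:ex} that the smooth surface
\begin{equation}\label{ex}
x_0x_3=x_1x_2,\quad x_4^2=x_0^2-x_1^2-x_2^2+2x_3^2,\quad
x_5^2=2x_0^2+3x_1^2+3x_2^2+2x_3^2
\end{equation}
has
\begin{equation}\label{exasy}
N(U,B)=\frac{32}{3\pi}B+O_\ep\bigl(B(\log B)^{-1+\ep}\bigr).
\end{equation}

One singular member of the family \eqref{X} is classical. An \emph{Euler brick}
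is a triple of positive integers $a<b<c$ for which $a^2+b^2$, $a^2+c^2$ and
$b^2+c^2$ are all squares; see Bremner \cite{Bre} for the associated geometry.
In this case two further fibrations are available, and we can save a power of
$B$.

\begin{theorem}\label{T3}
There are $O_\ep(B^{3/4+\ep})$ Euler bricks with $\gcd(a,b,c)=1$ and $c\le B$.
The total number of Euler bricks with $c\le B$ is
\[
c_EB+O_\ep(B^{3/4+\ep}),
\]
where $c_E>0$ is the sum of $1/c$ over all Euler bricks with $\gcd(a,b,c)=1$.
\end{theorem}

We should be clear about what is not proved. When $\kappa=0$ we have only the
upper bound of Theorem \ref{T1}. The full conjecture of Batyrev and Manin
remains open for all of our surfaces, and it predicts a power saving in Theorem
\ref{T2}. Nor do we determine the order of magnitude of the number of primitive
Euler bricks.

To prove Theorems \ref{T1} and \ref{T2} we start from the inequality
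$H(\pi_1(x))H(\pi_2(x))\le H(x)$. As in the work of de la Bret\`eche and
Browning \cite{BB} on a quartic del Pezzo surface, this allows one to use
whichever fibration has the smaller height. The critical fibres are those of
height $T\asymp B^{1/2}$, and there are about $B$ of them. Each maps onto two
conics, whose discriminants are of order $T^4$. Heath-Brown's method
\cite{HB97}, applied to either conic, bounds the number of relevant points by a
divisor function of its discriminant. Most fibres have no points at all, by the
sieve of Serre \cite{Ser}, but the divisor function is large on the others and
cancels this saving.

The key is to use both conics at once. The points of the fibre then lie in
lattices of determinant about $T^8$, inside a box of volume only $T^6$. We can
therefore afford to ignore the small prime factors of the discriminants, and it
is these which make the divisor function large. The outcome is a bound for the
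number of points per fibre all of whose moments are bounded, so that the sieve
saving is retained. The separation of small and large prime factors goes back to
Erd\H{o}s \cite{Erd}. Repulsion between points with the same reduction is also
the basis of the work of Helfgott and Venkatesh \cite{HV}, but for Theorems
\ref{T1} and \ref{T2} we need no information about Mordell--Weil ranks.

\subsection{Notation and conventions}
Implied constants may depend on $F$ and $G$, and $B$ is always large. We write
$|\cdot|$ for the supremum norm, $v_p$ for the $p$-adic valuation and $\tau$ for
the divisor function. The value of $\ep>0$ may change from line to line. Until
the end of \S\ref{sec:sum} we assume that $X$ is smooth. We state our auxiliary
results for $\pi_1$, and they hold equally for $\pi_2$ by symmetry.

\section{Preliminaries}

In this section we describe the fibres of $\pi_1$, and collect the estimates
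that we need for the set of their parameters.

\subsection{Geometry}
A rational point of $X$ cannot have $x_0=\dots=x_3=0$. It may therefore be
written as
\[
(x_0,\dots,x_5)=(s_0t_0,\,s_0t_1,\,s_1t_0,\,s_1t_1,\,y,\,w)
\]
with primitive vectors $\bs,\bt\in\Z^2$. The remaining equations become
\begin{equation}\label{fibre}
y^2=f(\bs,\bt),\qquad w^2=g(\bs,\bt),
\end{equation}
where $f$ and $g$ are integral forms of bidegree $(2,2)$. Thus $y$ and $w$ are
integers, and
\begin{equation}\label{hyp}
|\bs|\,|\bt|\le H(x).
\end{equation}
We take $\pi_1(x)=[\bt]$ and $\pi_2(x)=[\bs]$. Let $f_\bt$ and $g_\bt$ be the
binary quadratic forms in $\bs$ obtained by fixing $\bt$. We denote their
discriminants by $\Delta_f(\bt)$ and $\Delta_g(\bt)$, and their resultant by
$\Res(\bt)$, and we put $\Delta=\Delta_f\Delta_g$. Over any field of
characteristic other than $2$, the curve in $\PP^3$ defined by \eqref{fibre} is
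smooth exactly when $\Delta(\bt)\Res(\bt)\ne0$. It is then a geometrically
integral quartic curve which lies in no plane.

\begin{lemma}\label{geom}
\hfill
\begin{enumerate}
\item The quartic forms $\Delta_f$ and $\Delta_g$ are separable, and $\Res$ does
not vanish identically.
\item There is an even positive integer $R$ such that, for all primitive
$\bs,\bt\in\Z^2$, the contents of $f_\bt$ and $g_\bt$ divide $R$, and so does
the highest common factor of the four components of $\nabla f_\bt(\bs)$ and
$\nabla g_\bt(\bs)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Jacobian criterion, $X$ is smooth if and only if the curves $f=0$ and
$g=0$ in $\PP^1\times\PP^1$ are smooth and meet transversally. Each is then an
irreducible curve of genus one, and is a double cover of the $\bt$-line with
four distinct branch points. This gives (1).

Neither curve contains a fibre, so the three coefficients of $f_\bt$ have no
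common zero, and nor do those of $g_\bt$. If
$\nabla f_\bt(\bs)=\nabla g_\bt(\bs)=\mathbf{0}$ at some complex point, then
both curves pass through that point and are tangent there to the same fibre.
This contradicts transversality. Part (2) now follows from the Nullstellensatz.
\end{proof}

\subsection{Soluble fibres}

\begin{lemma}\label{kappa}
Let $\theta$ be a closed point at which $f_\theta=c\ell^2$, where $\ell$ is a
linear form over $\Q(\theta)$ and $c$ is not a square in $\Q(\theta)$. Then
$\delta_1(\theta)\le\frac12$. The same holds with $g$ in place of $f$. In
particular $\kappa\ge\frac12$ if one of the surfaces $y^2=f$ and $w^2=g$ has
Picard rank $2$.
\end{lemma}

\begin{proof}
Each component of the fibre lies in one of the planes $y=\pm\sqrt c\,\ell(\bs)$.
None lies in both, since the line $y=\ell(\bs)=0$ is not contained in the
quadric $w^2=g_\theta(\bs)$. Hence a Galois element which moves $\sqrt c$ fixes
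no component.

The classes of the two conic bundles on the surface $y^2=f$ span a space of
dimension $2$ in which no $(-1)$-curve, nor any sum of components taken one from
each of several singular fibres of the same bundle, can lie. Indeed this space
is fixed by $y\mapsto-y$, whereas such a sum $D$ and its image $D'$ have
$(D-D')^2<0$. If the Picard rank is $2$ it follows that $c$ is a non-square at
every singular fibre of either bundle, whence $\kappa_1,\kappa_2\ge\frac12$.
\end{proof}

Let $\cT(T)$ be the set of primitive $\bt\in\Z^2$ with $T/2<|\bt|\le T$ and
$\Delta(\bt)\Res(\bt)\neq0$. Loughran and Smeets \cite[Thm.~1.2]{LS}, extending
\cite{Ser}, bound the number of everywhere locally soluble fibres of any
morphism from a smooth projective variety to projective space with geometrically
integral generic fibre. For $\pi_1$ their exponent is our $\kappa_1$, and their
theorem gives the following.

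\begin{lemma}\label{sieve}
For $T\ge2$, the number of $\bt\in\cT(T)$ for which $\pi_1^{-1}([\bt])$ has a
rational point is $O(T^2(\log T)^{-\kappa_1})$.
\end{lemma}

\subsection{Lattices}
Let $\varrho(d)$ be the number of zeros of $\Delta$ in $\PP^1(\Z/d\Z)$. This is
a multiplicative function. If $p^j\mid\Delta(\bt)$ then $p^{\lceil j/2\rceil}$
divides $\Delta_f(\bt)$ or $\Delta_g(\bt)$. A fixed separable form has a bounded
number of projective zeros modulo any prime power, by Hensel's lemma. Hence
\begin{equation}\label{rho}
\varrho(p^j)\ll p^{\lfloor j/2\rfloor}
\end{equation}
uniformly in $p$ and $j$.

\begin{lemma}\label{lat}
For $1\le d\le T$ and $\eta>0$ we have
\begin{align}
\#\{\bt\in\cT(T): d\mid\Delta(\bt)\}&\ll \varrho(d)T^2/d,\label{lat1}\\
\#\{\bt\in\cT(T): |\Delta(\bt)|\le\eta T^8\}&\ll 1+\eta^{1/2}T^2.\label{lat2}
\end{align}
Moreover
\begin{equation}\label{lat3}
\sum_{\bt\in\cT(T)}|\Delta(\bt)|^{-1/6}\ll T^{2/3}.
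\end{equation}
\end{lemma}

\begin{proof}
A convex region of area $A$ containing the origin holds $O(1+A/d)$ primitive
vectors from a sublattice of $\Z^2$ of determinant $d$. To see this, order the
vectors in each quadrant by their arguments; consecutive ones then form
non-overlapping triangles with the origin, each of area at least $d/2$.

The vectors in \eqref{lat1} lie in $\varrho(d)$ lattices of determinant $d$.
Since the roots of $\Delta$ have multiplicity at most $2$, the vectors in
\eqref{lat2} lie in $O(1)$ sectors of radius $O(T)$ and angle $O(\eta^{1/2})$.
This proves the first two bounds. By \eqref{lat2}, the terms of \eqref{lat3}
with $D/2<|\Delta(\bt)|\le D$ contribute $O(D^{-1/6}+D^{1/3}T^{-2})$, and we sum
this over powers of $2$ with $1\le D\ll T^8$.
\end{proof}

\section{Upper bounds via determinants}

Throughout this section $\bt$ is a fixed primitive vector with
$\Delta(\bt)\Res(\bt)\ne0$. By a \emph{solution} we mean a vector
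$(s_0,s_1,y,w)\in\Z^4$ satisfying \eqref{fibre} with $\bs$ primitive, and we
write $n(\bt,Y)$ for the number of solutions with $|\bs|\le Y$. A positive
divisor $\Pi$ of $\Delta(\bt)$ is called \emph{unitary} if it is coprime to
$\Delta(\bt)/\Pi$. Our goal is the following result, in which all constants are
independent of $\bt$.

\begin{proposition}\label{P1}
Let $Y\ge1$.
\begin{enumerate}
\item There is a constant $c_0$ such that $n(\bt,Y)\ll\tau(\Pi)^2$ for any
unitary divisor $\Pi$ of $\Delta(\bt)$ with $\Pi\ge c_0Y^4|\bt|^2$.
\item In all cases
\[
n(\bt,Y)\ll_\ep|\bt|^\ep
\left\{1+\left(\frac{Y^4|\bt|^2}{|\Delta(\bt)|}\right)^{1/6}\right\}.
\]
\end{enumerate}
\end{proposition}

\subsection{The local conditions}
The next lemma is a version, for two conics at once, of the covering by lattices
used in \cite{HB97}.

\begin{lemma}\label{local}
Let $p^E\,\|\,\Delta(\bt)$. The solutions may be divided into at most
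$K_p(E+1)^2$ classes, such that the determinant $D$ of any four solutions in the
same class satisfies
\[
v_p(D)\ge E-O(v_p(R)).
\]
Here $K_p=1$ if $p\nmid R$, and $K_p\ll1$ otherwise.
\end{lemma}

\begin{proof}
Put $r=v_p(R)$, $e=v_p(\Delta_f(\bt))$ and $e'=v_p(\Delta_g(\bt))$, so that
$E=e+e'$. We first consider the equation $y^2=f_\bt(\bs)$ alone. At least one of
$f_\bt(1,0)$, $f_\bt(0,1)$ and $f_\bt(1,1)$ has valuation at most $r$. After a
unimodular change of $\bs$ we may thus write $f_\bt=as_0^2+bs_0s_1+cs_1^2$ with
$v_p(4a)\le3r$. With $\ell(\bs)=2as_0+bs_1$ we have
\begin{equation}\label{sq}
\ell(\bs)^2-4ay^2=\Delta_f(\bt)s_1^2\equiv0\pmod{p^e}.
\end{equation}
We classify solutions by the value of
\[
j=\min\bigl(v_p(y),\lceil e/2\rceil\bigr).
\]
It follows from \eqref{sq} that $p^j\mid\ell(\bs)$.

If $e-2j\le v_p(4a)$ then $v_p(y)\ge e-j-3r$, and we subdivide no further.
Otherwise $j=v_p(y)$, and $\gamma=\ell(\bs)/y$ is a $p$-adic integer with
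$\gamma^2\equiv4a\pmod{p^{e-2j}}$. This congruence has at most $2$ solutions if
$p\nmid R$, and $O(1)$ solutions if $p\mid R$, and each has valuation
$\frac12v_p(4a)$. We subdivide according to the residue class of $\gamma$. If
$\gamma_0$ represents the class, then
\[
v_p\bigl(y-\gamma_0^{-1}\ell(\bs)\bigr)
=v_p\bigl(y(\gamma_0-\gamma)/\gamma_0\bigr)\ge e-j-3r.
\]
We have now formed at most $2e+1$ classes, or $O(e+1)$ classes if $p\mid R$. For
each there is a linear form $L$ over $\Q_p$ such that all of its members satisfy
\begin{equation}\label{c1}
v_p(\ell(\bs))\ge j,\qquad v_p(y-L(\bs))\ge e-j-3r.
\end{equation}
Note that the content of $\ell$ has valuation $O(r)$.

We treat the equation $w^2=g_\bt(\bs)$ in the same way, and obtain conditions
\begin{equation}\label{c2}
v_p(\ell'(\bs))\ge j',\qquad v_p(w-L'(\bs))\ge e'-j'-3r.
\end{equation}
Since $(2e+1)(2e'+1)\le(E+1)^2$, the common refinement of the two partitions has
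the stated number of classes.

Take four solutions in one class as the rows of a matrix. By column operations
over $\Q_p$ we may replace $y$ and $w$ by $y-L(\bs)$ and $w-L'(\bs)$. We may also
make the first column the primitive part of either $\ell$ or $\ell'$. Thus
\eqref{c1} and \eqref{c2} yield
\[
v_p(D)\ge\max(j,j')+(e-j)+(e'-j')-O(r)=E-\min(j,j')-O(r).
\]
It remains to bound $\min(j,j')$. We have $j\le e$, and
\[
\frac{\partial f_\bt}{\partial s_0}=\ell(\bs),\qquad
2a\frac{\partial f_\bt}{\partial s_1}=b\,\ell(\bs)-\Delta_f(\bt)s_1.
\]
Hence both components of $\nabla f_\bt(\bs)$ have valuation at least $j-O(r)$, a
property which is unaffected by unimodular changes of variable. Similarly those
of $\nabla g_\bt(\bs)$ have valuation at least $j'-O(r)$. Lemma \ref{geom}(2)
therefore shows that $\min(j,j')=O(r)$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Let $\Pi$ be a unitary divisor of $\Delta(\bt)$. Applying Lemma \ref{local} at
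each prime factor of $\Pi$, we divide the solutions into $O(\tau(\Pi)^2)$
classes, in each of which every determinant $D$ is divisible by a fixed integer
$\Pi'\mid\Pi$ with $\Pi'\gg\Pi$. On the other hand $y,w\ll Y|\bt|$ when
$|\bs|\le Y$, so that
\begin{equation}\label{size}
D\ll Y^4|\bt|^2.
\end{equation}
If $\Pi\ge c_0Y^4|\bt|^2$ with $c_0$ sufficiently large, all these determinants
vanish. The solutions with $|\bs|\le Y$ in any one class then lie in a plane,
which meets the curve \eqref{fibre} in at most four points. Each point accounts
for at most two solutions, and (1) follows.

For (2) we take $\Pi=|\Delta(\bt)|$ and introduce an auxiliary prime, as in
Heath-Brown \cite{HB02}. By Chebyshev's estimates there is a prime
$q\nmid2\Delta(\bt)\Res(\bt)$ with
\[
q^6\Pi\ge c_0Y^4|\bt|^2,\qquad
q\ll\log(2|\bt|)+(Y^4|\bt|^2/\Pi)^{1/6}.
\]
The curve \eqref{fibre} is smooth modulo $q$, and has $O(q)$ points over
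$\mathbb{F}_q$. We subdivide our classes according to the reduction modulo $q$.
On each residue disc, after dividing by a coordinate which is a $q$-adic unit,
all four coordinates are power series over $\Z_q$ in a local parameter
$z\in q\Z_q$. The determinant of four points is an alternating power series in
$z_1,\dots,z_4$. It is therefore divisible by $\prod_{i<j}(z_i-z_j)$, and so by
$q^6$. Thus $q^6\Pi'\mid D$, and \eqref{size} again forces $D=0$. We conclude
that $n(\bt,Y)\ll q\,\tau(\Pi)^2$, which proves (2). \qed

\section{Summing over the fibres}\label{sec:sum}

Let $M_i(B,Z)$ be the number of $x\in X(\Q)$ with $H(x)\le B$ and
$H(\pi_i(x))\le Z$ which lie on a smooth fibre of $\pi_i$. In this section we
establish the following estimate.

\begin{proposition}\label{P2}
For $1\le Z\le B^{8/15}$ and $0<\ep<1$ we have
\[
M_i(B,Z)\ll_\ep Z^2(\log B)^{-(1-\ep)\kappa_i}+B^{19/20}.
\]
\end{proposition}

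\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
We first explain why this suffices. The singular fibres of $\pi_1$ and $\pi_2$
have finitely many geometric components. The lines have been removed from $U$,
and a component which is not defined over $\Q$ has $O(1)$ rational points. A
component of degree at least $3$ has $O_\ep(B^{2/3+\ep})$ points of height at
most $B$, by \cite[Thm.~5]{HB02}. A smooth conic $C$ has
$c_CB+O_\ep(B^{1/2+\ep})$ such points, as one sees by parametrising it, if it
has a rational point, and counting primitive lattice points in a plane region.
The singular fibres therefore contribute
\[
c_XB+O_\ep(B^{2/3+\ep})
\]
to $N(U,B)$.

By \eqref{hyp}, every remaining point has $|\bt|\le Z$ or $|\bs|\le B/Z$, so
that there are at most $M_1(B,Z)+M_2(B,B/Z)$ of them. With $Z=B^{1/2}$,
Proposition \ref{P2} shows that this is $O(B)$, and Theorem \ref{T1} follows.
With
\[
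Z^2=B(\log B)^{(\kappa_1-\kappa_2)/2}
\]
both terms are $O_\ep(B(\log B)^{-\kappa+\ep})$, and we obtain Theorem \ref{T2}.
\qed

\subsection{Removing the small primes}
The average of $\tau(|\Delta(\bt)|)$ is a positive power of $\log T$. We now
show that all the moments become bounded on discarding a factor of size at most
$T^{1/2}$.

\begin{lemma}\label{mom}
One may choose a unitary divisor $\Pi(\bt)\ge T^{-1/2}|\Delta(\bt)|$ of
$\Delta(\bt)$ for each $\bt\in\cT(T)$, in such a way that
\[
\sum_{\bt\in\cT(T)}\tau(\Pi(\bt))^k\ll_k T^2
\]
for every positive integer $k$.
\end{lemma}

\begin{proof}
For an integer $u\ge2$ let $m_u(\bt)$ be the largest divisor of $\Delta(\bt)$
composed of primes $p\le T^{1/u}$. Let $u(\bt)$ be the least $u\ge2$ for which
$m_u(\bt)\le T^{1/2}$, and put $\Pi(\bt)=|\Delta(\bt)|/m_{u(\bt)}(\bt)$. We may
suppose that $T$ is large in terms of $k$, and in particular that
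$|\Delta(\bt)|\le T^9$. Every prime factor of $\Pi(\bt)$ exceeds
$T^{1/u(\bt)}$, whence
\begin{equation}\label{tau}
\tau(\Pi(\bt))\le 2^{9u(\bt)}.
\end{equation}

Put $\nu=20k$ and $u_0=\lfloor(\log T)/(4\nu)\rfloor$. We claim that
\begin{equation}\label{tail}
\#\{\bt\in\cT(T):u(\bt)>u\}\ll_k T^2e^{-\nu u/2}\qquad(2\le u\le u_0).
\end{equation}
For this we use a form of Rankin's trick. Write $z=T^{1/u}$ and
$\sigma=\nu/\log z$, so that $z\le T^{1/2}$ and $\sigma\le\frac14$. Let $h$ be
the multiplicative function with $n^\sigma=\sum_{d\mid n}h(d)$. Then
\[
0\le h(p^j)=p^{j\sigma}-p^{(j-1)\sigma}\le p^{j\sigma}\sigma\log p.
\]
If $u(\bt)>u$ then $m_u(\bt)>T^{1/2}$. Multiplying its prime factors together
one at a time, we find a divisor $d_0$ of $m_u(\bt)$ with $T^{1/2}<d_0\le T$.
Hence
\[
e^{\nu u/2}=T^{\sigma/2}\le d_0^\sigma
\le\sum_{\substack{d\mid\Delta(\bt),\ d\le T\\ p\mid d\Rightarrow p\le z}}h(d).
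\]
Summing over $\bt$ and using \eqref{lat1}, we see that the left-hand side of
\eqref{tail} is
\[
\ll T^2e^{-\nu u/2}\prod_{p\le z}
\Bigl(1+\sum_{j\ge1}h(p^j)\varrho(p^j)p^{-j}\Bigr).
\]
By \eqref{rho} the sum over $j$ is
\[
\ll\sigma\log p\sum_{j\ge1}p^{j\sigma-\lceil j/2\rceil}
\ll \sigma p^{2\sigma}\frac{\log p}{p}\le\sigma e^{2\nu}\frac{\log p}{p}.
\]
Since $\sigma\sum_{p\le z}p^{-1}\log p\ll\nu$, the product is $O_k(1)$, and
\eqref{tail} follows.

By \eqref{tau} and \eqref{tail}, the vectors with $u(\bt)\le u_0$ contribute
\[
\ll_k T^2\sum_{u\ge2}2^{9ku}e^{-10k(u-1)}\ll_k T^2
\]
to the sum in the lemma. The case $u=u_0$ of \eqref{tail} shows that there are
$O_k(T^{15/8})$ other vectors, and for these the bound $\tau(n)\ll_\ep n^\ep$
suffices.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}
We take $i=1$. In view of \eqref{hyp} we have $M_1(B,Z)\le\sum_T S(T)$, where
$T$ runs over the values $2^{-j}Z\ge1$ with $j\ge 0$, and
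\[
S(T)=\sum_{\bt\in\cT(T)}n(\bt,2B/T).
\]
For any subset $\mathcal{E}\subseteq\cT(T)$, Proposition \ref{P1}(2) and
\eqref{lat3} give
\begin{equation}\label{cr}
\sum_{\bt\in\mathcal{E}}n(\bt,2B/T)\ll_\ep
B^\ep\bigl(\#\mathcal{E}+B^{2/3}T^{1/3}\bigr).
\end{equation}
Here $B^{2/3}T^{1/3}\le B^{38/45}$. If $T\le B^{8/17}$ we take
$\mathcal{E}=\cT(T)$, and deduce that $S(T)\ll_\ep B^{16/17+\ep}$.

Suppose now that $B^{8/17}<T\le B^{8/15}$. We apply \eqref{cr} to the set
$\mathcal{E}$ on which $|\Delta(\bt)|\le T^{15/2}$. By \eqref{lat2} it has
$O(T^{7/4})$ elements, so it contributes $O_\ep(B^{14/15+\ep})$ to $S(T)$. For
the remaining $\bt$, the divisor supplied by Lemma \ref{mom} has
$\Pi(\bt)\ge T^7$. On the other hand $B/T\le T^{9/8}$, so that
\[
(2B/T)^4|\bt|^2\ll T^{13/2}.
\]
Proposition \ref{P1}(1) therefore applies, and gives
$n(\bt,2B/T)\ll\tau(\Pi(\bt))^2$.

Only the fibres with a rational point can contribute. Let $\mathcal{S}$ be the
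set of their parameters in $\cT(T)$. For any positive integer $k$, H\"older's
inequality and Lemmas \ref{sieve} and \ref{mom} show that
\[
\sum_{\bt\in\mathcal{S}}\tau(\Pi(\bt))^2
\le(\#\mathcal{S})^{1-1/k}
\Bigl(\sum_{\bt\in\cT(T)}\tau(\Pi(\bt))^{2k}\Bigr)^{1/k}
\ll_k T^2(\log B)^{-(1-1/k)\kappa_1}.
\]
We choose $k>1/\ep$ and sum over $T$. Since $14/15<16/17<19/20$, the proposition
follows. \qed

\section{An example}\label{sec:ex}

For the surface \eqref{ex} we have
\begin{align*}
f_\bt&=(t_0^2-t_1^2)s_0^2+(2t_1^2-t_0^2)s_1^2,\\
g_\bt&=(2t_0^2+3t_1^2)s_0^2+(3t_0^2+2t_1^2)s_1^2,
\end{align*}
and both forms are symmetric in $\bs$ and $\bt$. The discriminants $\Delta_f$
and $\Delta_g$ are visibly separable, so the curves $f=0$ and $g=0$ are smooth.
The resultant is
\[
\Res(\bt)=(5t_0^4-2t_0^2t_1^2-8t_1^4)^2.
\]
It has four distinct roots, none of them rational. At each of these $f_\bt$ and
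$g_\bt$ are proportional and separable. The two curves thus meet in eight
distinct points, and hence transversally, so that $X$ is smooth.

The form $\Delta_g$ has two irreducible factors, each with splitting field
$\Q(\sqrt{-6})$. At the corresponding closed points $g_\theta$ is a square
multiplied by $-10$ or $15$, and neither number is a square in that field. Lemma
\ref{kappa} therefore gives $\kappa\ge1$.

The only singular fibres of $\pi_1$ over rational points are those with
$\bt=(1,\pm1)$. Each consists of the two conics
\[
y=\pm s_1,\qquad w^2=5(s_0^2+s_1^2),
\]
on which the height is $|w|$. The fibration $\pi_2$ provides four more conics of
the same shape. Writing $|w|=5z$, and counting the primitive representations of
$5z^2$ as a sum of two squares, we find that each conic has
\[
4\sum_{\substack{z\le B/5\\ p\mid z\Rightarrow p\equiv1\,(\mathrm{mod}\,4)}}
2^{\omega(5z)}
\]
points of height at most $B$, where $\omega$ counts distinct prime factors. The
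Dirichlet series with coefficients $2^{\omega(z)}$ on these integers is
\[
\frac{\zeta(s)L(s,\chi_{-4})}{(1+2^{-s})\zeta(2s)},
\]
which has residue $1/\pi$ at $s=1$. Passing to $2^{\omega(5z)}$ changes the
Euler factor at $5$ from $\frac32$ to $\frac52$ at that point. Hence
$c_C=4/(3\pi)$ for each of the eight conics, and \eqref{exasy} follows from
Theorem \ref{T2}.

\section{Euler bricks}

The aim of this section is to prove Theorem \ref{T3}. We shall use the following
theorem of Bombieri and Zannier \cite{BZ}; see also Naccarato \cite{Nac}.

\begin{lemma}\label{BZ}
Let $e_1,e_2,e_3$ be distinct integers of modulus at most $Z$. Then the curve
$\eta^2=(\xi-e_1)(\xi-e_2)(\xi-e_3)$ has $O_\ep(Z^\ep)$ rational points for
which $\xi$ has height at most $Z$. The implied constant depends only on $\ep$.
\end{lemma}

\subsection{A parametrisation}
Consider an Euler brick whose edges have no common factor and are at most $B$.
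We relabel the edges $a,b,c$ so that $a$ is odd, and put
\[
z_1,z_2=\sqrt{a^2+b^2}\pm b,\qquad z_3,z_4=\sqrt{a^2+c^2}\pm c.
\]
These are positive integers, with
\begin{equation}\label{eb}
z_1z_2=z_3z_4=a^2,\qquad (z_1-z_2)^2+(z_3-z_4)^2=w^2
\end{equation}
for some integer $w$. These equations define a surface of the shape \eqref{X}. A
prime dividing all the $z_i$ would divide $a$, $2b$ and $2c$, so there is no
such prime.

For each prime $p$, the valuations of $z_1,\dots,z_4$ take the form
$n+k$, $n-k$, $n+l$, $n-l$, where $n=v_p(a)=\max(|k|,|l|)$. We may write $(k,l)$
as the sum of $n-\min(|k|,|l|)$ copies of one of
\[
(1,0),\ (-1,0),\ (0,1),\ (0,-1)
\]
and $\min(|k|,|l|)$ copies of one of
\[
(1,1),\ (-1,-1),\ (1,-1),\ (-1,1).
\]
We take these multiplicities as the $p$-adic valuations of positive integers
$u_1,\dots,u_4$ and $v_1,\dots,v_4$, in the order listed. Then
$a=\prod_i u_iv_i$, and
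\begin{equation}\label{tor}
\begin{aligned}
z_1&=u_1^2u_3u_4v_1^2v_3^2, &\qquad z_3&=u_1u_2u_3^2v_1^2v_4^2,\\
z_2&=u_2^2u_3u_4v_2^2v_4^2, & z_4&=u_1u_2u_4^2v_2^2v_3^2.
\end{aligned}
\end{equation}
Each of the four pairs $(u_1,u_2)$, $(u_3,u_4)$, $(v_1,v_2)$ and $(v_3,v_4)$
consists of coprime integers.

\subsection{Proof of Theorem \ref{T3}}
Let $(s,t)$ be a pair whose product is largest. The other six variables have
product at most $B^{3/4}$, so that there are $O_\ep(B^{3/4+\ep})$ choices for
them. We fix these, and show that $O_\ep(B^\ep)$ values of $(s,t)$ remain. We
claim that the last equation in \eqref{eb} becomes
\begin{equation}\label{even}
w^2=As^4+Cs^2t^2+A't^4,
\end{equation}
with fixed integer coefficients such that $AA'=M^2$ for a positive integer $M$,
and $C\ne\pm2M$.

If $(s,t)=(u_1,u_2)$, then \eqref{tor} gives $z_1=\alpha s^2$, $z_2=\beta t^2$
and $z_3-z_4=\gamma st$ with fixed integers $\alpha,\beta,\gamma$. Thus
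$M=\alpha\beta$ and $C=\gamma^2-2\alpha\beta$, so that
\[
(C+2M)s^2t^2=4c^2,\qquad (C-2M)s^2t^2=4(c^2-a^2).
\]
Neither vanishes, because $2a^2$ is not a square. The pair $(u_3,u_4)$ is
handled symmetrically.

If $(s,t)=(v_1,v_2)$, then
$(z_1,z_2,z_3,z_4)=(\alpha s^2,\beta t^2,\gamma s^2,\delta t^2)$ with fixed
positive integers satisfying $\alpha\beta=\gamma\delta$. Here
$A=\alpha^2+\gamma^2$, $A'=\beta^2+\delta^2$ and $C=-4\alpha\beta$. We find that
$M=\alpha\delta+\beta\gamma$ and
\[
C^2-4M^2=-4(\alpha\delta-\beta\gamma)^2.
\]
This vanishes only if $z_1z_4=z_2z_3$. By \eqref{eb} we would then have $b=c$,
which is impossible. For the pair $(v_3,v_4)$ the roles of $z_3$ and $z_4$ are
interchanged. The excluded relation is then $z_1z_3=z_2z_4$, which fails since
$z_1>z_2$ and $z_3>z_4$. This proves the claim.

Now put $\xi=(w/st)^2$. From \eqref{even} we obtain
\[
\xi(\xi-C-2M)(\xi-C+2M)
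=\left\{\frac{w}{st}\left(\frac{As^2}{t^2}-\frac{A't^2}{s^2}\right)\right\}^2.
\]
The three roots on the left are distinct integers. They, and the height of
$\xi$, are bounded by a fixed power of $B$. Lemma \ref{BZ} therefore leaves
$O_\ep(B^\ep)$ values of $\xi$. Each gives at most two positive values of $s/t$,
and so at most two coprime pairs $(s,t)$. This proves the first assertion of the
theorem.

Finally, we return to the labelling $a<b<c$. Every Euler brick is an integer
multiple of a unique primitive one, so the total number with largest edge at
most $B$ is $\sum\lfloor B/c\rfloor$, the sum being over primitive bricks. By
the first assertion and partial summation, the series $c_E=\sum1/c$ converges,
and its terms with $c>B$ total $O_\ep(B^{-1/4+\ep})$. Hence
\[
\sum\lfloor B/c\rfloor=c_EB+O_\ep(B^{3/4+\ep}).
\]
The brick $(44,117,240)$ shows that $c_E>0$. \qed

\end{document}
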